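\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Map}{Map}

\begin{document}

\title[Topological Tverberg in Dimension Three]
{Counterexamples to the Topological Tverberg Conjecture in Dimension Three, via Perfect Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $r$ that is not a prime power we construct a continuous map from the $4(r-1)$-simplex to $\R^3$ under which no $r$ pairwise disjoint faces meet. Hence the Topological Tverberg Conjecture fails in every dimension $d\ge3$. We also construct such maps to $\R^d$ from a simplex with $r(d-3)$ vertices, which is within $4r$ of the optimum whenever $r+1$ is a prime power.
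\end{abstract}

\section{Introduction}

A continuous map $\Delta_N\to\R^d$ is an \emph{almost $r$-embedding} if no $r$ pairwise disjoint faces have images with a common point. Let $N_r(d)$ be the least $N$ for which there is no such map, that is, the largest number of vertices of a simplex that admits one. The \emph{Topological Tverberg Theorem} of B\'ar\'any, Shlosman \& Sz\H{u}cs \cite{BSS} and \"Ozaydin \cite{Oz} gives $N_r(d)=(r-1)(d+1)$ for prime powers~$r$. The \emph{Topological Tverberg Conjecture} predicted this value for all $r$, and it is correct for $d=1$.

Now let $r$ not be a prime power. Frick \cite{Fr} and Blagojevi\'c, Frick \& Ziegler \cite{BFZ} refuted the conjecture for $d\ge3r+1$. They combined \"Ozaydin's work with the ``$r$-fold Whitney trick'' of Mabillard \& Wagner \cite{MW} and a reduction from \cite{Gr,BFZ14}. The range was extended to $d\ge3r$ in \cite{MW}, and to $d\ge2r+1$ by Avvakumov, Mabillard, Skopenkov \& Wagner \cite{AMSW}, whose smallest example is a map $\Delta_{70}\to\R^{13}$. (In \cite{BFZ} their bound is quoted as $2r$.) In all these constructions the dimension grows with $r$, and \cite[Conj.\,5.5]{BFZ} proposed that the original conjecture survives for $d\le r$. It does not.

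\begin{theorem}\label{thm:three}
If $r$ is not a prime power, then there is an almost $r$-embedding $\Delta_{4(r-1)}\to\R^3$. Consequently
\[
N_r(d)\ \ge\ (r-1)(d+1)+\big\lfloor\tfrac{d+1}4\big\rfloor ,
\]
and the Topological Tverberg Conjecture fails for every $d\ge3$.
\end{theorem}

For $r=6$ this is a map $\Delta_{20}\to\R^3$. The proof, in Sections \ref{sec:identity}--\ref{sec:three}, uses neither the $r$-fold Whitney trick nor \"Ozaydin's theorem.

For $d>r$ the value conjectured in \cite{BFZ} is $r(d+1)-1$. The best lower bound so far for large $d$, due to Avvakumov, Karasev \& Skopenkov \cite{AKS}, is $r(d+1)-r\lceil\frac{d+2}{r+1}\rceil-1$. It grows in $d$ with slope $r-1+\frac1{r+1}$, and Theorem~\ref{thm:three} already improves it for every $d$. In Section~\ref{sec:large} we reach the conjectured slope $r$, by an independent argument.

\begin{theorem}\label{thm:large}
If $r$ is not a prime power and $d\ge4$, then $N_r(d)\ge r(d-3)$.
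\end{theorem}

The plane is now the only dimension in which the conjecture is undecided. We do not settle that case, and we do not determine $N_r(d)$ exactly.

\section{Cuts and matchings, an identity}\label{sec:identity}

Put $m=r-1$. Sierksma's configuration in $\R^3$ consists of four clusters of $m$ points and one further point, and it has a single Tverberg point. We will superimpose several copies of it, with signs that add up to $1$, and cancel all their Tverberg points inside one disk. This section supplies the identity behind the cancellation.

Fix a set $A$ of size $2m$. Let $\Lambda$ be the group of antisymmetric functions $G\colon A\times A\to\Z$. We view $G$ as a graph whose edges are the pairs on which it is nonzero, and call it a \emph{star at $a$} if all its edges contain $a$. For $I\subseteq A$ put $G_I(a,a')=\mathbf 1_I(a')-\mathbf 1_I(a)$. This complete bipartite graph has a perfect matching if and only if $|I|=m$.

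Let $Y$ be the following $2$-complex with vertex set $\Lambda$. Any two distinct vertices are joined by one edge of color $b$ and one of color $c$. We attach $2$-cells along
\begin{enumerate}[(Y1)]
\item every monochromatic triangle;
\item the two edges between $0$ and $G$, whenever $G\neq0$ has no perfect matching;
\item every closed walk $G,\ G+X,\ G+X+X',\ G+X',\ G$ with colors $b,c,b,c$, where $X$ and $X'$ are nonzero stars at the same element of $A$.
\end{enumerate}
Let $\theta(G)\in\pi_1(Y,0)$ be the loop that goes from $0$ to $G$ in color $b$ and returns in color $c$, with $\theta(0)=1$.

\begin{lemma}\label{lem:identity}
If $r$ is not a prime power, then there are $m$-element sets $I_1,\dots,I_k\subset A$, not necessarily distinct, and signs $\eps_i=\pm1$ with
\[
\eps_1+\dots+\eps_k=1\qquad\text{and}\qquad\theta(G_{I_1})^{\eps_1}\cdots\theta(G_{I_k})^{\eps_k}=1 .
\]
\end{lemma}

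\begin{proof}
Collapse the simply connected subcomplex of color $b$. The $c$-edge from $G$ to $G'$ then represents $\theta(G)\theta(G')^{-1}$, and (Y3) reads
\[
\theta(G+X)\,\theta(G+X+X')^{-1}=\theta(G)\,\theta(G+X')^{-1}.
\]
If $G$ has no edge at $a$, then $\theta(G)=1$ by (Y2). So for all stars $X,X'$ at $a$,
\begin{equation}\label{eq:add}
\theta(G+X+X')=\theta(G+X')\,\theta(G+X).
\end{equation}
For $x\colon A\to\Z^2$ let $G^x(a,a')=\det(x_a,x_{a'})$. By \eqref{eq:add}, $\theta(G^x)$ is a homomorphism in each variable $x_a$ separately.

Take $S\subseteq A$ with $|S|=m+j$, where $1\le j\le m$. Put $x_a=(1,1)$ on $S$ and $x_a=(1,0)$ elsewhere. Then $G^x=G_S$ has no perfect matching, so $\theta(G^x)=1$. Now expand $(1,1)=(0,1)+(1,0)$ at the elements of $S$, one after the other. This writes $1$ as the product, in some order, of the $\theta(G_I)$ over all $I\subseteq S$. The factors with $|I|\ne m$ are trivial, and we are left with a relation consisting of $\binom{m+j}{m}$ factors, each with exponent $+1$.

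The number $\binom{m+j}m$ is the coefficient of $t^j$ in $(1-t)^{-r}$. Given a prime $p$, let $j\ge1$ be the largest power of $p$ dividing $r$. Then $j\le m$ by hypothesis. Since $(1-t)^{-r}\equiv(1-t^j)^{-r/j}$ modulo $p$, we get $\binom{m+j}m\equiv r/j\not\equiv0$. So these binomial coefficients have greatest common divisor $1$, and a suitable concatenation of the relations and their inverses has exponent sum $1$.
\end{proof}

The relations just used are a noncommutative form of the Garnir relations among determinants. Coprime binomial coefficients also drive the construction of equivariant maps in \cite{AKS}. From now on we fix the $I_i$ and $\eps_i$, and write $G_i=G_{I_i}$.

\section{Three ingredients}

A family of sets $U_\sigma$, indexed by the nonempty faces of a simplex, will be called \emph{$r$-free} if $U_\tau\subseteq U_\sigma$ for $\tau\subseteq\sigma$, and no $r$ sets with pairwise disjoint indices have a common point.
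\smallskip

\noindent\textbf{Ingredient 1: The identity yields chains in a disk.}
Let $\Sigma$ be a convex polygon with vertices $v_1,b_1,c_1,\dots,v_k,b_k,c_k$ in counterclockwise order, except that $b_i$ and $c_i$ change places if $\eps_i=-1$. For $\tau\subseteq\{b,c\}$ let $\tau_i$ be the corresponding simplex $\emptyset$, $b_i$, $c_i$ or $[b_i,c_i]$. We use polyhedral chains, augmented so that the boundary of a point is the empty simplex, and write $e\tau$ for the concatenation of oriented simplices.

\begin{lemma}\label{lem:disk}
For all ordered pairs $e$ of distinct elements of $A$ and all $\tau\subseteq\{b,c\}$ there are $|\tau|$-chains $\psi(e\tau)$ in $\Sigma$, antisymmetric in $e$, with
\begin{equation}\label{eq:psi}
\partial\psi(e\tau)=\sum_i\eps_iG_i(e)\,\tau_i-\psi(e\,\partial\tau).
\end{equation}
The union $P_{e\tau}$ of the supports of the $\psi(e\tau')$, $\tau'\subseteq\tau$, has the following properties.
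\begin{enumerate}[\rm(P1)]
\item $P_{e\tau}\cap\partial\Sigma$ is the union of the $\tau_i$ with $G_i(e)\ne0$.
\item Let $M$ be a perfect matching of $A$, and choose $\tau_e\subseteq\{b,c\}$ for each $e\in M$. If some $\tau_e$ omits $b$ and some $\tau_e$ omits $c$, then $\bigcap_{e\in M}P_{e\tau_e}=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
The loop of Lemma~\ref{lem:identity} is null-homotopic, so it bounds a \emph{picture}, the dual of a van Kampen diagram; see \cite{BP}. This is a polygonal graph in $\Sigma$, possibly with closed arcs, whose arcs are colored $b$ or $c$ and whose regions $\mathcal R$ have labels $G_{\mathcal R}\in\Lambda$. It meets $\partial\Sigma$ only where a $b$-arc ends at $b_i$ or a $c$-arc ends at $c_i$. The label along the side $[b_i,c_i]$ is $G_i$, and along all other sides it is $0$. Around each interior node, the labels and colors spell the boundary of a $2$-cell of $Y$.

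Put $\psi(ebc)=\sum_{\mathcal R} G_{\mathcal R}(e)\,\mathcal R$. Sorting its boundary by color,
\[
\partial\psi(ebc)=\sum_i\eps_iG_i(e)[b_i,c_i]+\psi(eb)-\psi(ec),
\]
defines $\psi(eb)$ on the $b$-arcs and $\psi(ec)$ on the $c$-arcs. As $\partial\partial=0$, we may put
\[
\psi(e)=\sum_i\eps_iG_i(e)\,b_i-\partial\psi(eb)=\sum_i\eps_iG_i(e)\,c_i-\partial\psi(ec).
\]
Then \eqref{eq:psi} holds, and $\psi(e)$ is supported at points that lie on arcs of both colors. At a node of type (Y3) the label jumps by the same amount $X$ across both $b$-arcs, so $\psi(e)$ vanishes there. Hence $\psi(e)$ is supported at nodes of type (Y2). Property (P1) follows from the boundary labels.

A common point in (P2) lies on arcs of both colors, so it is a node of type (Y2) or (Y3). In the first case $M$ would be a perfect matching of the label $G$ at that node, which has none. In the second case no $\tau_e$ is empty, so $\tau_e=\{b\}$ and $\tau_{e'}=\{c\}$ for two different edges $e,e'\in M$. Then $e$ is an edge of $X$ and $e'$ is an edge of $X'$. These are stars at the same element, so $e$ and $e'$ meet, a contradiction.
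\end{proof}

\noindent\textbf{Ingredient 2: Only the 2-skeleton matters.}
The next lemma is the case $d=3$ of the winding number reduction of Sch\"oneborn \& Ziegler \cite{SZ}. We include the short proof. Write $\Delta=\Delta_{4m}$.

\begin{lemma}\label{lem:wind}
Let $(X_\sigma)$ be an $r$-free family of compact subsets of $\R^3$, indexed by the faces of $\Delta$. Let $g\colon\Delta^{(2)}\to\R^3$ be continuous with $g(\sigma)\subseteq X_\sigma$. If $g|_{\partial\sigma}$ is null-homologous in $X_\sigma$ for every $3$-face $\sigma$, then there is an almost $r$-embedding $\Delta\to\R^3$.
\end{lemma}

\begin{proof}
After replacing the $X_\sigma$ by small neighborhoods, we may assume that $g$ is piecewise linear and in general position. Let $Z$ be the finite set of points common to the images of pairwise disjoint faces of $\Delta^{(2)}$ whose codimensions $3-\dim\sigma$ add up to $3$. If the codimensions add up to more than $3$, there is no common point.

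For a $3$-face $\sigma$, the complement in $\R^3$ of the finite set $Z\setminus X_\sigma$ is simply connected. By the Hurewicz theorem $g$ extends over $\sigma$ within this complement. Extend arbitrarily over all higher faces.

Pairwise disjoint faces $\sigma_1,\dots,\sigma_r$ satisfy $\sum_j(3-\dim\sigma_j)\ge4r-(4m+1)=3$. So if their images share a point, then all of them have dimension at most $3$ and the point is in $Z$. It then lies in every $X_{\sigma_j}$, which is impossible.
\end{proof}

\noindent\textbf{Ingredient 3: Chain maps yield continuous maps.}
Chain maps as substitutes for almost embeddings appear in \cite{GPPTW}. We need to pass back from a chain map to a continuous map. For a convex $3$-polytope $\Omega$ and $U\subseteq\Omega$, write $\overline U=U/(U\cap\partial\Omega)$, with the collapsed set as base point.

\begin{lemma}\label{lem:real}
Let $r\ge4$, and let $(U_\sigma)$ be an $r$-free family of compact polyhedra in $\Omega$, indexed by the faces of $\Delta$. Let $\varphi$ be an augmentation-preserving chain map from $\Delta$ to $\Omega$ such that $\varphi(\sigma)$ is supported in $U_\sigma$. Assume:
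\begin{enumerate}[\rm(i)]
\item $U_x\subseteq\partial\Omega$ for every vertex $x$;
\item for every edge and every triangle $\sigma$, the space $\overline U_\sigma$ is connected with free fundamental group;
\item for every edge $e$, the class of $\varphi(e)$ in $H_1(\overline U_e)$ is represented by a based loop that is null-homotopic in $\overline U_\sigma$ for all triangles $\sigma\supset e$.
\end{enumerate}
Then there is an almost $r$-embedding $\Delta\to\R^3$.
\end{lemma}

\begin{proof}
We attach abstract cells to $\partial\Omega$, by induction on the dimension of $\sigma$. Start with $(U_\sigma\cap\partial\Omega)\cup\bigcup_{\tau\subsetneq\sigma}O_\tau$, and attach finitely many new $1$-cells and $2$-cells, labeled $\sigma$, to obtain a simply connected complex $O_\sigma$. Put $\widehat U_\sigma=U_\sigma\cup O_\sigma$. Then $\widehat U_\sigma/O_\sigma=\overline U_\sigma$, and for edges and triangles the quotient map is an isomorphism on $\pi_1$ and on $H_1$.

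For each face $\sigma$ of dimension at most $2$ we construct a map $g\colon\sigma\to\widehat U_\sigma$, extending the maps on its boundary, and a singular chain $h(\sigma)$ in $\widehat U_\sigma$ with
\[
\partial h(\sigma)=g(\sigma)-\varphi(\sigma)-h(\partial\sigma),
\]
where the last term is absent for vertices. For a vertex $x$ take any $g(x)\in U_x$ and choose $h(x)$ in the connected space $O_x$. For an edge take a path that projects to the homotopy class given by (iii). The right-hand side is then a cycle that vanishes in $H_1(\overline U_e)$, so it is a boundary.

For a triangle, $g|_{\partial\sigma}$ is null-homotopic by (iii), so it extends. Since $\pi_1(\widehat U_\sigma)$ is free, $\pi_2(\widehat U_\sigma)\to H_2(\widehat U_\sigma)$ is onto by Hopf's theorem. We can therefore alter the extension by a sphere so that the right-hand side becomes a boundary. For a $3$-face $\sigma$ it follows that $g(\partial\sigma)=\partial(\varphi(\sigma)+h(\partial\sigma))$ is null-homologous in $\widehat U_\sigma$.

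The closed exterior of $\Omega$ is simply connected. So the inclusion $\Omega\subset\R^3$ extends over the new cells, and by pushing outward we may send all open cells into $\R^3\setminus\Omega$. Perturb each open cell into general position as it is mapped, by amounts that tend to zero at its boundary. Then no four distinct open cells have a common image point.

Let $X_\sigma$ be the image of $\widehat U_\sigma$. We have $X_\sigma\cap\Omega=U_\sigma$. Disjoint faces share no new cell, so a point outside $\Omega$ lies in at most three sets $X_\sigma$ with pairwise disjoint indices. Thus $(X_\sigma)$ is $r$-free, and Lemma~\ref{lem:wind} applies.
\end{proof}

\section{Counterexamples in dimension three}\label{sec:three}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let the vertex set of $\Delta$ be the disjoint union $A\cup\{v\}\cup B\cup C$, where $|B|=|C|=m$. Collapsing $B$ to $b$ and $C$ to $c$ maps $\Delta$ simplicially onto the simplex $L$ with vertex set $A\cup\{v,b,c\}$. We define $U$ and $\varphi$ on $L$, pull them back to $\Delta$, and verify the hypotheses of Lemma~\ref{lem:real}.

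Let $\Omega$ be a bipyramid over $\Sigma$ with apexes $o^+$ and $o^-$, and let $p_i^\pm$ be the barycenter of the facet $[o^\pm,b_i,c_i]$. The quadrilaterals $[p_i^+,b_i,c_i]\cup[p_i^-,b_i,c_i]$ are pairwise disjoint disks in $\partial\Omega$. Let $Q$ be their union, a simplicial complex. For $a\in A$ put $p_i(a)=p_i^+$ if $a\in I_i$, and $p_i(a)=p_i^-$ otherwise.

Write a face of $L$ as $\sigma=\alpha\tau$, with $\alpha\subseteq A\cup\{v\}$ and $\tau\subseteq\{b,c\}$. Let $Q_\sigma$ be the subcomplex of $Q$ spanned by all $p_i(a)$ with $a\in\alpha\cap A$ and all vertices of the $\tau_i$. In each of the four cases below, $U_\sigma$ will contain the sets of the faces of $\sigma$ and satisfy
\begin{equation}\label{eq:Q}
U_\sigma\cap Q=Q_\sigma .
\end{equation}

\emph{Case 1: $\alpha$ is empty or a single $a\in A$.} Put $U_\sigma=Q_\sigma$, $\varphi(\tau)=\sum_i\eps_i\tau_i$ and $\varphi(a\tau)=\sum_i\eps_i\,p_i(a)*\tau_i$. This preserves the augmentation because $\sum_i\eps_i=1$.

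\emph{Case 2: $\alpha=\{v\}$.} Put $U_{vbc}=\Sigma$ and $\varphi(vbc)=\Sigma$. For the other $\tau$, let $U_{v\tau}$ be the subcomplex of $\partial\Sigma$ spanned by the $v_i$ and the $\tau_i$. The equation $\partial\Sigma=\varphi(bc)-\varphi(vc)+\varphi(vb)$ defines $\varphi(vb)$ in $U_{vb}$ and $\varphi(vc)$ in $U_{vc}$. Then $\varphi(v):=\varphi(b)-\partial\varphi(vb)=\varphi(c)-\partial\varphi(vc)$ has total weight $1$ and is supported in $U_{vb}\cap U_{vc}=U_v$.

\emph{Case 3: $\alpha=e=(a,a')$ is a pair in $A$.} Put
\[
z^\pm(e\tau)=\sum_i\eps_iG_i(e)\,p_i^\pm*\tau_i-\psi(e\tau),\qquad
\varphi(e\tau)=o^+*z^+(e\tau)-o^-*z^-(e\tau).
\]
By \eqref{eq:psi} we have $\partial z^\pm(e\tau)=-z^\pm(e\,\partial\tau)$. Moreover $z^+(e\tau)-z^-(e\tau)=\varphi(a'\tau)-\varphi(a\tau)$. Hence
\[
\partial\varphi(e\tau)=\varphi(a'\tau)-\varphi(a\tau)+\varphi(e\,\partial\tau),
\]
as required. Let $U_{e\tau}$ be the union of $Q_{e\tau}$, the suspension $\{o^+,o^-\}*P_{e\tau}$, and the convex hulls of $\{o^\pm,p_i^\pm\}\cup\tau_i$ for all $i$ with $G_i(e)\ne0$. These convex hulls lie in $\partial\Omega$. Property (P1) gives \eqref{eq:Q}, and $U_{e\tau}\cap\Sigma\subseteq P_{e\tau}\cup Q$.

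\emph{Case 4: all other $\alpha$}, by induction on the dimension of $\sigma$. Take the union of $Q_\sigma$ and the sets of the proper faces of $\sigma$. Add finitely many arcs in $(\partial\Omega\setminus Q)\cup Q_\sigma$ to make its intersection with $\partial\Omega$ connected. This is possible because all vertices of $Q$ lie on the boundary of $Q$. Let $U_\sigma$ be the cone over the result from an interior point $o$ of $\Omega$, and put $\varphi(\sigma)=o*\varphi(\partial\sigma)$.
\smallskip

\emph{The family is $r$-free on $\Delta$.} Suppose that a point $y$ lies in the sets of pairwise disjoint faces $\sigma_1,\dots,\sigma_r$ of $\Delta$. If $y\in Q$, pick a vertex of the smallest simplex of $Q$ containing $y$. By \eqref{eq:Q} this vertex lies in every $Q_{\sigma_j}$. So all $r$ faces meet one and the same of the sets $I_i$, $A\setminus I_i$, $B$, $C$, which has only $r-1$ elements.

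If $y\notin Q$, then no $\sigma_j$ falls under Case~1. Since $|A\cup\{v\}|=2r-1$, one face has $\alpha=\{v\}$, and the other $m$ faces meet $A$ in the edges $e$ of a perfect matching. The first face forces $y\in\Sigma$. The others force $y\in P_{e\tau_e}\setminus Q$, so $y\notin\partial\Sigma$ by (P1). Hence the first face uses a vertex of $B$ and a vertex of $C$. Among the other $m$ faces, one must then miss $B$ and one must miss $C$. This contradicts (P2).
\smallskip

\emph{Conditions} (i)--(iii). Condition (i) is clear. In Cases 1 and 2 the space $\overline U_\sigma$ is a point or a $2$-sphere. In Case~4 it is a contractible polyhedron modulo a connected one, so it is simply connected. In Case~3 it is the reduced suspension of $P_{e\tau}/(P_{e\tau}\cap\partial\Sigma)$, where dividing by the empty set adds a base point. Its fundamental group is therefore free on the components of $P_{e\tau}$ that miss $\partial\Sigma$. This gives (ii), and leaves (iii) to be checked only for edges $e\subset A$ and the spaces $\overline U_{eb}$ and $\overline U_{ec}$.

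The group $\pi_1(\overline U_e)$ is free on the finite set $P_e$, and $\varphi(e)$ has the homology class $\pm\psi(e)$. Write this class as a sum of signed letters from $P_e$. Their product in any order represents it, and we must find a good order.

The map to $\pi_1(\overline U_{eb})$ sends a letter to the generator of its component, or to $1$ if that component meets $\partial\Sigma$. By \eqref{eq:psi}, the signs add up to zero on each component that misses $\partial\Sigma$. So the letters that are not sent to $1$ can be grouped into pairs with mutually inverse images. Do the same for $\overline U_{ec}$. The union of the two pairings splits the letters into alternating paths and cycles, possibly single letters. List the letters along each of these in turn. Under either map every such block reduces to $1$: unpaired letters vanish, adjacent pairs cancel, and finally the two ends of a cycle cancel if they are paired. This proves (iii), and Lemma~\ref{lem:real} yields an almost $r$-embedding $\Delta_{4m}\to\R^3$.
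\smallskip

For the last assertion we use joins, as in \cite[Lemma~5.2]{BFZ}. If $f$ and $f'$ are almost $r$-embeddings into $\R^{d}$ and $\R^{d'}$, then so is the map $(1-t)x+tx'\mapsto(t,(1-t)f(x),tf'(x'))$ into $\R^{d+d'+1}$. Hence $N_r(d+d'+1)\ge N_r(d)+N_r(d')$. Apply this repeatedly with $N_r(3)\ge4(r-1)+1$ and $N_r(0)=r-1$.
\end{proof}

\section{How many vertices are needed in high dimensions?}\label{sec:large}

To prove Theorem~\ref{thm:large} we project $k+1$ clusters of $r$ vertices onto $\Delta_k$, in the spirit of the prismatic maps of \cite{MW}. The Tverberg tuples in each fiber are then the hyperedges of a hypergraph. We separate them by a coloring with values in $\R^4$ that varies continuously with the fiber.

Fix distinct primes $\ell,\ell'$ dividing $r$. Let $q\in\{\ell,\ell',\ell\ell'\}$, $\Gamma=\Z/q$ and $R=\Z[1/q]$. A \emph{hyperedge} of $\Gamma^{s+1}$ is an $r$-tuple of elements, not necessarily distinct, with sum $(1,\dots,1)$. No hyperedge is a constant tuple, because $q$ divides $r$. Let
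\[
F_q^s=\{h\colon\Gamma^{s+1}\to\R^4 : h\text{ is constant on no hyperedge}\}.
\]
This is the complement of finitely many linear subspaces of codimension at least $4$. So it is simply connected, with finitely generated homotopy groups.

Call a matrix over $\Gamma$ \emph{affine} if all its row sums are $1$. Affine matrices preserve hyperedges, so they act contravariantly on the spaces $F_q^s$. In particular, deleting a coordinate gives coface maps $F_q^{s-1}\to F_q^s$. Their alternating sums make $\pi_t(F_q^\bullet)$ a cochain complex.

\begin{lemma}\label{lem:vanish}
$H^s(\pi_t(F_q^\bullet)\otimes R)=0$ for all $s\ge t\ge2$.
\end{lemma}

The averaging in the proof is in the spirit of generic representation theory in coprime characteristic \cite{Ku}. The passage from homology to homotopy is a Serre class argument; compare \cite{KM}.

\begin{proof}
\emph{Step 1: A subdivision operator.} Let $K$ be a coset of a subgroup of some $\Gamma^W$, with $W$ finite. Let $\lambda(K)$ be the number of prime factors of $|K|$, counted with multiplicity. Let $C_s(K)$ be the free $R$-module on $K^{s+1}$, with the simplicial boundary $\partial$. For $y=(y_0,\dots,y_s)$ let $\langle y\rangle$ be the coset of all affine combinations of the $y_i$, and let $\mu_y\in C_0(K)$ be the average of its elements. Put $\rho=1$ and $T=0$ in degree $0$, and recursively
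\[
\rho(y)=\mu_y*\rho(\partial y),\qquad T(y)=y_0*(y-\rho y-T\partial y),
\]
where $*$ prepends a vertex. As for barycentric subdivision, $\partial\rho=\rho\partial$ and $\partial T+T\partial=1-\rho$.

We claim that $\rho(\partial y)=0$ if $\lambda\langle y\rangle<s$. For $s=1$ this holds because $y_0=y_1$. For $s\ge2$ we have $\rho(\partial y)=\sum\pm\mu_{y'}*\rho(\partial y')$, summed over the facets $y'$ of $y$. If $\langle y'\rangle\ne\langle y\rangle$, then $\lambda\langle y'\rangle<s-1$, and $\rho(\partial y')=0$ by induction. So we may replace each $\mu_{y'}$ by $\mu_y$, which gives $\mu_y*\rho(\partial\partial y)=0$. Therefore
\begin{equation}\label{eq:rho}
\rho=0\ \text{ on } C_s(K)\quad\text{whenever }\lambda(K)<s .
\end{equation}

Since $\mu_y$ is the average of $\xi y$ over all affine rows $\xi$, the operators $\partial,\rho,T$ are $R$-linear combinations of affine matrices, independent of $K$. The identities between them hold formally, as one sees by taking for $y$ the standard basis of $\Gamma^{s+1}$. Thus they act on $\pi_t(F_q^\bullet)\otimes R$, and $\rho$ induces the identity on its cohomology. It suffices to show that $\rho$ is nilpotent on $\pi_t(F_q^s)\otimes R$ for $s\ge t$.
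\smallskip

\emph{Step 2: Weights.} Fix $s$ and write $F=F_q^s$. A \emph{module} is a finitely generated abelian group $M$ with a right action of the monoid of square affine matrices of size $s+1$. Below, $p$ ranges over the primes not dividing $q$. Say that $M$ has \emph{weight at most $w$} if each of its simple subquotients of characteristic $p$ is a subquotient of $\Map(K^{s+1},\F_p)$ for some coset $K$ with $\lambda(K)\le w$.

This property passes to subquotients and extensions. It can be tested on the modules $M/pM$, because a subquotient killed by $p$ is a subquotient of some $M/p^nM$, whose layers are quotients of $M/pM$. Weights add under tensor products over $\F_p$, since $\lambda(K\times K')=\lambda(K)+\lambda(K')$.

If $M$ has weight less than $s$, then by \eqref{eq:rho} the operator $\rho$ kills all these simple subquotients. It is then nilpotent on the torsion of $M\otimes R$, and on the free quotient modulo every $p$, hence on $M\otimes R$. So it remains to prove that $\pi_t(F)$ has weight at most $t-1$.
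\smallskip

\emph{Step 3: $H_t(F;\F_p)$ has weight at most $t-1$ for $t\ge1$.} We use the Goresky--MacPherson formula \cite{GM,ZZ}. It decomposes $\widetilde H_t(F;\F_p)$ into summands $\widetilde H^{\operatorname{codim}V-t-2}((\hat0,V);\F_p)$, one for each flat $V\neq\hat0$ in the intersection lattice of the arrangement. The summand of $V$ is detected in the complement of the subspaces that contain $V$.

A flat $V$ consists of the functions that are constant on the blocks of a partition of $\Gamma^{s+1}$. Let $W$ be the union of the blocks with more than one element, and let $n\ge1$ be $|W|$ minus the number of these blocks. Then $\operatorname{codim}V=4n$, and the order complex of $(\hat0,V)$ has dimension at most $n-2$. So $V$ contributes only if $t\ge3n$. Let $F_V$ be the space of functions $W\to\R^4$ that are constant on no hyperedge lying inside a block. It follows that the restriction maps $F\to F_V$ with $3n\le t$ are jointly injective on $H_t(-;\F_p)$.

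Let $K_V\subseteq\Gamma^W$ be the set of functions with sum $1$ on every hyperedge inside a block. It is a coset, nonempty because it contains the coordinate functions. Each of the blocks in $W$ contains a hyperedge, and the linear form of that hyperedge takes the value $1$, so it is onto $\Gamma$. Hence $|K_V|$ divides $q^n$, and $\lambda(K_V)\le2n\le t-1$ if $3n\le t$.

Every $y\in K_V^{s+1}$ is a map $W\to\Gamma^{s+1}$ that sends these hyperedges to hyperedges, so it induces a map $F\to F_V$. One such $y$ is the inclusion. Together these maps give an injective homomorphism of modules
\[
H_t(F;\F_p)\longrightarrow\bigoplus_{V:\,3n\le t}\Map\big(K_V^{s+1},H_t(F_V;\F_p)\big),
\]
and the target has weight at most $t-1$.
\smallskip

\emph{Step 4: $\pi_t(F)$ has weight at most $t-1$.} We induct on $t\ge2$. Let $F'$ be the functorial Postnikov section of $F$ that retains the groups $\pi_j=\pi_j(F)$ for $j<t$. There is a natural exact sequence
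\[
H_{t+1}(F';\Z)\longrightarrow\pi_t(F)\longrightarrow H_t(F;\Z).
\]
By Step 3 and universal coefficients it suffices to bound the weight of $H_{t+1}(F';\F_p)$. By the Serre spectral sequence, its composition factors occur in degree $t+1$ of $\bigotimes_{2\le j<t}H_*(K(\pi_j,j);\F_p)$.

By the Cartan--Serre computation, the algebra $H^*(K(\pi_j,j);\F_p)$ is generated by Steenrod operations applied to classes of degrees $j$ and $j+1$. These two cohomology groups are naturally dual to $\pi_j/p\pi_j$ and to the kernel of $p$ on $\pi_j$, both of weight at most $j-1$. Thus the module in question embeds in a sum of tensor products of such factors, where a factor coming from $\pi_j$ accounts for degree at least $j$. A single factor has weight at most $t-2$. A product of $u\ge2$ factors of total degree $t+1$ has weight at most $t+1-u\le t-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
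For a sequence $E^\bullet$ of simply connected spaces with coface maps, let $\Tot E$ be the space of all sequences of maps $\Delta_s\to E^s$ that commute with the cofaces. The functor $\Tot$ preserves weak equivalences and homotopy pullbacks. The obstructions to constructing a point of $\Tot E$ lie in the groups $H^{t+1}(\pi_tE^\bullet)$, and those to joining two points lie in the groups $H^t(\pi_tE^\bullet)$; see \cite{BK,Bo}.

Write $[1/q]$ for functorial localization away from $q$. By Lemma~\ref{lem:vanish}, the space $\Tot(F_q[1/q])$ is nonempty and path-connected for each of our three values of $q$. Put $E=F_{\ell\ell'}$. Reduction modulo $\ell$ and modulo $\ell'$ preserves hyperedges and induces maps $F_\ell\to E$ and $F_{\ell'}\to E$. Hence $\Tot(E[1/\ell])$ and $\Tot(E[1/\ell'])$ are nonempty. The exact sequence
\[
0\to\Z\to\Z[1/\ell]\oplus\Z[1/\ell']\to\Z[1/\ell\ell']\to0
\]
shows that $E$ is weakly equivalent to the homotopy pullback of $E[1/\ell]\to E[1/\ell\ell']\leftarrow E[1/\ell']$. Since $\Tot(E[1/\ell\ell'])$ is path-connected, $\Tot E$ is nonempty.

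Let $k=d-4$ and $\Gamma=\Z/\ell\ell'$. A point of $\Tot E$ gives functions $h_t\colon\Gamma^{k+1}\to\R^4$, depending continuously on $t\in\Delta_k$. Each $h_t$ depends only on the coordinates in the support of $t$, and as a function of those coordinates it is constant on no hyperedge.

Consider the simplex with the $r(d-3)$ vertices $(i,j)$, where $1\le i\le r$ and $0\le j\le k$. For a point $x=(x_{ij})$ define $t(x)\in\Delta_k$ by $t_j(x)=\sum_ix_{ij}$. Define $\chi(x)\in\Gamma^{k+1}$ by $\chi_j(x)=1$ if $x_{1j}>0$, and $\chi_j(x)=0$ otherwise. Let $J$ be the subcomplex of faces that have at most one vertex $(i,j)$ for each $j$. On a closed face of $J$, the coordinate $\chi_j$ is constant wherever $t_j>0$. Hence $H(x)=h_{t(x)}(\chi(x))$ is continuous on $J$. Extend $H$ continuously to the whole simplex, and put
\[
f(x)=(t(x),H(x))\in\Delta_k\times\R^4\subset\R^d .
\]

Suppose that points $x^1,\dots,x^r$ from pairwise disjoint faces have the same image, with first component $t$. For each $j$ with $t_j>0$, each of these points uses one of the $r$ vertices $(i,j)$. So each uses exactly one, and exactly one of them uses $(1,j)$. Thus all the points lie in $J$, and $\chi(x^1),\dots,\chi(x^r)$ form a hyperedge on the support of $t$. Then $H(x^1),\dots,H(x^r)$ are not all equal, a contradiction.
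\end{proof}

The upper bound $N_r(d)\le r(d+1)-1$ holds if $r+1$ is a prime power \cite[Thm.\,5.1]{BFZ}, and if $2r+1$ is a prime \cite[Sect.\,3]{FS}. (The erratum in \cite{FS} concerns the claim for general $r$, not this case.) These two cases cover all $r\le33$ that are not prime powers.

\begin{corollary}
Let $r$ not be a prime power, and suppose that $r+1$ is a prime power or $2r+1$ is a prime. Then $r(d-3)\le N_r(d)\le r(d+1)-1$ for all $d\ge4$. In particular $N_r(d)/d\to r$ as $d\to\infty$.
\end{corollary}

Theorem~\ref{thm:three} disproves \cite[Conj.\,5.5]{BFZ} in the range $3\le d\le r$, while Theorem~\ref{thm:large} confirms its lower bound for $d>r$ up to an additive term $4r$. We expect that this term need not depend on $r$, but we have no proof.

\begin{conjecture}
There is an absolute constant $\gamma$ such that $N_r(d)\ge r(d+1)-\gamma$ for all $d\ge1$ and all $r$ that are not prime powers.
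\end{conjecture}

\begin{thebibliography}{99}\small

\bibitem{AKS} S. Avvakumov, R. Karasev, A. Skopenkov, \emph{Stronger counterexamples to the topological Tverberg conjecture}, Combinatorica 43 (2023); arXiv:1908.08731.

\bibitem{AMSW} S. Avvakumov, I. Mabillard, A. Skopenkov, U. Wagner, \emph{Eliminating higher-multiplicity intersections, III. Codimension 2}, Israel J. Math. 245 (2021); arXiv:1511.03501.

\bibitem{BSS} I. B\'ar\'any, S. B. Shlosman, A. Sz\H{u}cs, \emph{On a topological generalization of a theorem of Tverberg}, J. London Math. Soc. 23 (1981).

\bibitem{BFZ14} P. V. M. Blagojevi\'c, F. Frick, G. M. Ziegler, \emph{Tverberg plus constraints}, Bull. London Math. Soc. 46 (2014).

\bibitem{BFZ} P. V. M. Blagojevi\'c, F. Frick, G. M. Ziegler, \emph{Barycenters of polytope skeleta and counterexamples to the topological Tverberg conjecture, via constraints}, J. Eur. Math. Soc. 21 (2019); arXiv:1510.07984.

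\bibitem{BP} W. A. Bogley, S. J. Pride, \emph{Calculating generators of $\Pi_2$}, in: Two-dimensional Homotopy and Combinatorial Group Theory, London Math. Soc. Lecture Note Ser. 197, 1993.

\bibitem{Bo} A. K. Bousfield, \emph{Homotopy spectral sequences and obstructions}, Israel J. Math. 66 (1989).

\bibitem{BK} A. K. Bousfield, D. M. Kan, \emph{Homotopy Limits, Completions and Localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{Fr} F. Frick, \emph{Counterexamples to the topological Tverberg conjecture}, Oberwolfach Reports 12 (2015); arXiv:1502.00947.

\bibitem{FS} F. Frick, P. Sober\'on, \emph{The topological Tverberg problem beyond prime powers}, arXiv:2005.05251, with erratum (2023).

\bibitem{GPPTW} X. Goaoc, P. Pat\'ak, Z. Pat\'akov\'a, M. Tancer, U. Wagner, \emph{Bounding Helly numbers via Betti numbers}, in: A Journey Through Discrete Mathematics, Springer, 2017.

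\bibitem{GM} M. Goresky, R. MacPherson, \emph{Stratified Morse Theory}, Springer, 1988.

\bibitem{Gr} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. 20 (2010).

\bibitem{Ku} N. J. Kuhn, \emph{Generic representation theory of finite fields in nondescribing characteristic}, Adv. Math. 272 (2015).

\bibitem{KM} A. Kupers, J. Miller, \emph{Representation stability for homotopy groups of configuration spaces}, J. Reine Angew. Math. 737 (2018).

\bibitem{MW} I. Mabillard, U. Wagner, \emph{Eliminating higher-multiplicity intersections, I. A Whitney trick for Tverberg-type problems}, arXiv:1508.02349.

\bibitem{Oz} M. \"Ozaydin, \emph{Equivariant maps for the symmetric group}, preprint, 1987.

\bibitem{SZ} T. Sch\"oneborn, G. M. Ziegler, \emph{The Topological Tverberg Theorem and winding numbers}, J. Combin. Theory Ser. A 112 (2005); arXiv:math/0409081.

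\bibitem{ZZ} G. M. Ziegler, R. T. \v{Z}ivaljevi\'c, \emph{Homotopy types of subspace arrangements via diagrams of spaces}, Math. Ann. 295 (1993).

\end{thebibliography}

\end{document}
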